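# Automorphy of Dwork motives in every odd dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd $N\ge 3$ we prove that the rank $N-1$ motive of the degree $N$ Dwork hypersurface is automorphic over $\mathbf Q$ for a positive proportion of rational parameters. In particular its $L$-function is entire. More generally, we treat hypergeometric families of any rank with a point of maximal unipotent monodromy and parameters of odd order. The proof is an induction on the rank. It rests on a new automorphy lifting theorem that allows both a reducible residual representation and $p$-th roots of unity in the base field.

## 1. Introduction

Roy [Ro] studies the weight 3 paramodular forms attached to symmetric cubes of elliptic curves. These account for the motives with Hodge numbers $(1,1,1,1)$ that come from elliptic curves. The analogous motives $\mathrm{Sym}^{n-1}H^1(E)$ of any rank are automorphic by Newton and Thorne [NT]. The underlying problem is to prove automorphy for motives with Hodge numbers $(1,\dots,1)$ that do not come from a smaller group.

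The standard test case is the Dwork family
$$X_\lambda:\quad x_1^N+\dots+x_N^N=N\lambda\,x_1\cdots x_N .$$
Let $N\ge3$ be odd, put $n=N-1$, and let $\lambda\in\mathbf Q\setminus\{1\}$. Let $V_\lambda$ be the part of $H^{n-1}(X_{\lambda,\overline{\mathbf Q}},\overline{\mathbf Q}_p)$ fixed by $\{(\zeta_i)\in\mu_N^N:\prod\zeta_i=1\}$. It is an $n$-dimensional symplectic representation of $G_{\mathbf Q}$ with Hodge–Tate weights $0,\dots,n-1$.

**Previous results.**

* For all $N$, *potential* automorphy is known, by Harris, Shepherd-Barron and Taylor [HST] and in general by Patrikis and Taylor [PT]. This gives only meromorphic continuation of $L(V_\lambda,s)$.
* For $N=3$, $V_\lambda$ comes from an elliptic curve and is modular [BCDT].
* For $N=5$, Yamauchi [Ya, Cor. 6.4], building on [TY] and [BCGP], proved automorphy for $\lambda<1$ under a 2-adic condition and an irreducibility condition. The method uses an icosahedral description of the mod 2 representation that is special to rank four.

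For $N\ge7$, I know of no fibre with Zariski dense image in $\mathrm{GSp}_n$ that was previously proved automorphic.

**Theorem A.** *For every odd $N\ge3$ there are an integer $M\ge1$ and a thin set $\Theta\subset\mathbf Q$ with the following property. If $\lambda\in\mathbf Q\setminus\Theta$ has denominator divisible by $M$, then $V_\lambda$ is attached to a cuspidal automorphic representation of $\mathrm{GL}_{N-1}(\mathbf A_{\mathbf Q})$. In particular $L(V_\lambda,s)$ is entire.*

Thin sets have density zero, so these $\lambda$ have positive density when ordered by height.

**Corollary.** *For every even $n$ and prime $p$, there are infinitely many pairwise twist-inequivalent cuspidal representations of $\mathrm{GL}_n(\mathbf A_{\mathbf Q})$ that are cohomological of weight zero, have rational Hecke eigenvalues, and have $p$-adic Galois image Zariski dense in $\mathrm{GSp}_n$.*

For $n=4$ these give weight 3 paramodular newforms, by the transfer used in [Ro, §1].

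Theorem A is a case of a result on hypergeometric motives. Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be nonzero elements of $\frac1N\mathbf Z/\mathbf Z$, where $N\geq 3$ is odd and $n$ is now arbitrary. In §2 we recall the representation $\rho_{\alpha,t}$ of $G_{\mathbf Q(\zeta_N)}$ that corresponds to ${}_nF_{n-1}(\alpha;1,\dots,1;t)$.

Call a subset of $\mathbf Q$ *negligible* if its preimage under $s\mapsto s^m$ is thin for every $m\geq1$. A statement holds *for almost all small $t$* if, for some $M$, it holds for all $t\in\mathbf Q$ outside a negligible set whose numerator is divisible by $M$. This notion is stable under finite conjunctions.

**Theorem B.** *For every such $\alpha$, the representation $\rho_{\alpha,t}$ is automorphic over $\mathbf Q(\zeta_N)$ for almost all small $t$.*

We do not treat all fibres or parameters of even order, and we do not make $M$ explicit. The main tool is the following theorem.

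**Theorem C.** *Let $p$ be an odd prime, $F$ a CM field containing $\zeta_p$, and $n\ge2$. Let $\rho:G_F\to\mathrm{GL}_n(\overline{\mathbf Q}_p)$ be continuous, semisimple and almost everywhere unramified, with $\rho^c\cong\rho^\vee\varepsilon^{1-n}$. Put $\Gamma=\bar\rho(G_F)$. Assume:*

1. *$\rho$ is potentially ordinary at every place above $p$.*
2. *There are an $\iota$-ordinary RACSDC representation $\pi$ with $\overline{r_\iota(\pi)}\cong\bar\rho$, and a place prime to $p$ at which both $\rho$ and $r_\iota(\pi)$ are Steinberg.*
3. *$\Gamma$ has no quotient of order $p$ and contains an element with $n$ distinct eigenvalues.*
4. *Either $\Gamma$ is irreducible and primitive, or $p>n$ and $\bar\rho=\bar\sigma\oplus1$ with $\bar\sigma$ irreducible. In the latter case, $\bar\sigma(G_F)$ contains a regular unipotent element if $n\ge3$, and $\bar\sigma^2\ne1$ if $n=2$.*

*Then $\rho$ is automorphic.*

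The residually reducible lifting theorems of Thorne [T1] and Allen–Newton–Thorne [ANT] require $\zeta_p\notin F$, as well as $p>3$ and $p\nmid n$. Our congruences come from parameters of order $p$, which force $\zeta_p\in F$.

**Method and credits.** Modulo $p$, one can change $\alpha$ by $p$-power torsion. Darmon [Da] used congruences of this kind to propagate modularity in rank two, conditionally on a lifting conjecture; see also [GPR]. We add a congruence that changes the rank:
$$\bar\rho_{(\beta,1/p),t}\cong\bar\rho_{\beta,t}\oplus1 .$$
We exploit it by level raising and residually reducible lifting, as Clozel and Thorne [CT] did for symmetric powers.

The proof of Theorem C follows the strategy of Skinner–Wiles [SW], [T1] and [ANT], with Taylor's Ihara avoidance [Ta]. As in [T2], one dual Selmer class survives and is cancelled by an $H^0$ term. The main new step is Lemma 4.5, which produces Taylor–Wiles primes without computing the cohomology of the image.

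**Conventions.** For each $p$ fix $\iota:\overline{\mathbf Q}_p\cong\mathbf C$. The cyclotomic character $\varepsilon$ has Hodge–Tate weight $-1$, and $\bar\rho$ is the semisimplified reduction of $\rho$. Over a CM field, *automorphic* means isomorphic to $r_\iota(\pi)$ for a regular algebraic, conjugate self-dual, cuspidal (RACSDC) $\pi$.

A representation is *Steinberg* at $v\nmid p$ if its monodromy operator has a single Jordan block. It is *potentially ordinary* at $v\mid p$ if, over a finite extension of $F_v$, it is upper triangular with inertia acting on the diagonal by $1,\varepsilon^{-1},\dots,\varepsilon^{1-n}$.

We freely use local–global compatibility, and soluble base change and descent [BGGT, Lemma 2.2.2]. If $\pi$ has weight zero and is a twist of Steinberg at all places above $p$, then it is $\iota$-ordinary [Ge, §5], and so $r_\iota(\pi)$ is potentially ordinary [T1, Thm. 2.4].

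## 2. Hypergeometric representations

Put $K=\mathbf Q(\zeta_N)$ and $U=\mathbf P^1_K\setminus\{0,1,\infty\}$. An element $a\in\frac1N\mathbf Z/\mathbf Z$ gives a character of $\mu_N$. The cover $y^N=1-x$ then gives a rank one sheaf $\mathcal L_a$ on $\mathbf A^1\setminus\{1\}$. For $a\neq0$,
$$R\Gamma_c(\mathbf A^1_{\bar K}\setminus\{1\},\mathcal L_a)=0,\qquad R\Gamma_c(\mathbf A^1_{\bar K}\setminus\{0,1\},\mathcal L_a)=\overline{\mathbf Q}_p[-1],\tag{2.1}$$
with trivial Galois action. Let $f:(\mathbf A^1\setminus\{1\})^n\to\mathbf A^1$ be the product map, and set
$$\mathcal L_\alpha=\boxtimes_i\mathcal L_{\alpha_i},\qquad \mathcal H_\alpha=R^{n-1}f_!\mathcal L_\alpha .$$
Let $\rho_{\alpha,t}$ be the stalk of $\mathcal H_\alpha$ at $t\in\mathbf Q\setminus\{0,1\}$.

Up to a constant twist, this multiplicative convolution is a hypergeometric sheaf of Katz. We use the following facts from [K1, Thm. 8.4.2], transported to characteristic zero by specialization.

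* On $U$, the sheaf $\mathcal H_\alpha$ is lisse of rank $n$ and pure of weight $n-1$. The other $R^if_!\mathcal L_\alpha$ vanish there, and the $!$- and $*$-convolutions agree.
* The geometric monodromy is irreducible and is generated by local monodromies $u$ at $0$ and $h$ at $\infty$. The element $u$ is regular unipotent. The eigenvalues of $h$ are the $e^{2\pi i\alpha_j}$, up to simultaneous inversion. The monodromy $hu^{-1}$ at $1$ is a pseudo-reflection.

**Lemma 2.1.** *For all but finitely many $t$, the semisimplifications of the $\rho_{\alpha,t}$, as $p$ varies, form a pure, totally odd, polarized weakly compatible system. Its Hodge–Tate weights are $0,\dots,n-1$, and $\rho_{\alpha,t}^c\cong\rho_{\alpha,t}^\vee\varepsilon^{1-n}$.*

*Proof.* The representation is a $\mu_N^n$-eigenspace in $H_c^{n-1}$ of the smooth $\mathbf Q$-variety
$$Y_t=\{y_i^N=1-x_i\ne0,\ \textstyle\prod x_i=t\}.$$
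Being pure of weight $n-1$, it embeds in the cohomology of an equivariant smooth compactification. The trace formula and the comparison theorems give a weakly compatible system.

Each Galois conjugate of $\alpha$ gives a polarized complex variation of Hodge structure with a regular unipotent local monodromy. By Schmid's theorem it has $n$ consecutive nonzero Hodge numbers. Since $\dim Y_t=n-1$, they occur in degrees $0,\dots,n-1$.

For all but finitely many $t$, generic base change shows that cup product pairs the $\alpha$- and $(-\alpha)$-eigenspaces perfectly into $\varepsilon^{1-n}$. A complex conjugation $c$ exchanges these eigenspaces. Cup product is $(-1)^{n-1}$-symmetric and $\varepsilon^{1-n}(c)=(-1)^{n-1}$. Hence $(x,y)\mapsto x\cup cy$ is symmetric, which is total oddness. ∎

**Lemma 2.2.** *Let $p\mid N$.*

1. *If $\alpha-\alpha'$ has $p$-power order, then $\bar\rho_{\alpha,t}\cong\bar\rho_{\alpha',t}$.*
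2. *If $\alpha=(\beta,1/p)$, then $\bar\rho_{\alpha,t}\cong\bar\rho_{\beta,t}\oplus1$.*

*Proof.* In the Grothendieck group of mod $p$ representations, $(-1)^{n-1}[\bar\rho_{\alpha,t}]$ is the compactly supported Euler characteristic of $\bar{\mathcal L}_\alpha$ on $f^{-1}(t)$. This proves (1).

In (2), $\bar{\mathcal L}_{1/p}$ is trivial. Forgetting $x_n$ identifies $f^{-1}(t)$ with the complement of $\{x_1\cdots x_{n-1}=t\}$ in $(\mathbf A^1\setminus\{0,1\})^{n-1}$. So (2.1) gives
$$(-1)^{n-1}[\bar\rho_{\alpha,t}]=(-1)^{n-1}[1]-(-1)^{n-2}[\bar\rho_{\beta,t}].\qquad∎$$

**Lemma 2.3.** *Let $v$ be a place of $K$ above a prime $q\ne p$. If $v(t)$ is large enough, then $\rho_{\alpha,t}|_{G_{K_v}}$ is Steinberg, with semisimplification $\bigoplus_{i=0}^{n-1}\varepsilon^{-i}$.*

*Proof.* The group $G_{K_v((t))}$ preserves the flag $\ker(u-1)^i$. By (2.1) and excision, the stalk of $\mathcal H_\alpha$ at $0$ is the trivial character. Since $f$ is affine, Artin vanishing shows that $\mathcal H_\alpha$ has no sections supported at a point. So this stalk is the first step of the flag. Using $\log u$, we see that the graded pieces are $1,\varepsilon^{-1},\dots,\varepsilon^{1-n}$.

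The reduction of a lattice in $\mathcal H_\alpha$ becomes trivial over $K'((t^{1/e}))$ for some $e$ and some finite $K'/K_v$. Algebraic power series have positive radius of convergence. So, putting $t=q^as$ with $a$ a large multiple of $e$, the reduction is already trivial over $\mathcal O_{K'}[[s^{1/e}]][1/qs]$.

Over this ring $\mathcal H_\alpha$ has pro-$p$ monodromy. By Abhyankar's lemma, each Galois cover of $p$-power degree is split by extending $K'$ and extracting a root of $s$. Thus $\pi_1(\mathcal O_{K_v}[[s]][1/qs])$ acts through its quotient $\hat{\mathbf Z}(1)\rtimes G_{K_v}=G_{K_v((s))}$. Specializing at $s$ with $v(s)>0$ gives
$$\rho_{\alpha,t}(g)=u^{\kappa_s(g)}\rho_0(g).$$
Here $\kappa_s$ is the Kummer cocycle, and $\rho_0$ is a fixed triangular representation with diagonal $(\varepsilon^{-i})$. The monodromy operator is $v(s)\log u$ plus a fixed strictly upper triangular matrix. It is regular when $v(s)$ is large. ∎

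**Lemma 2.4.** *Fix $p$. For almost all small $t$, the $p$-adic representation $\rho_{\alpha,t}$ is irreducible on every open subgroup and is potentially ordinary above $p$. If it equals $r_\iota(\pi)$, then $\pi$ is a twist of Steinberg above $p$, hence $\iota$-ordinary.*

*Proof.* Choose a prime $q\ne p$. Apply Lemma 2.3 to the $p$-adic representation at $q$, and to the $q$-adic representation at $p$.

Consider an $m$-dimensional subspace, $m>0$, that is stable under an open subgroup. Its determinant is an algebraic character, of weight $m(n-1)$ by purity. At a Steinberg place the subspace is the $m$-th step of the flag, so the weight is $m(m-1)$. Hence $m=n$.

By [PT, Thm. 2.1], a regular, pure, totally odd, polarized weakly compatible system becomes a sum of automorphic systems over a finite CM extension. Here there is just one summand. Its automorphic representation has weight zero. By the $q$-adic realization, it is a twist of Steinberg above $p$. It is therefore $\iota$-ordinary, and potential ordinarity follows. The same reasoning applies to $\pi$. ∎

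**Lemma 2.5.** *Let $p\mid N$. Suppose one of the following holds.*

* *(i) The prime-to-$p$ parts of the $\alpha_j$ are nonzero and distinct, and have nonzero sum.*
* *(ii) $\alpha$ has order prime to $p$, and $p$ exceeds a bound depending only on $\alpha$.*

*Then, for $t$ outside a negligible set, $\bar\rho_{\alpha,t}(G_K)$ is irreducible and primitive and has no quotient of order $p$. It contains a regular unipotent element and an element with distinct eigenvalues. In case (i), the latter can be chosen without the eigenvalue $1$.*

*Proof.* Let $\Gamma^g\trianglelefteq\Gamma$ be the geometric and arithmetic monodromy groups of the reduction of a lattice in $\mathcal H_\alpha$. We keep the names $u,h$ for the reductions. They have no common eigenvalue, and $h-u$ has rank one.

A proper nonzero invariant subspace would give $h=u$ on that subspace or on the quotient. So $\Gamma^g$ is irreducible. Also $\ker(u-1)\cap\ker(h-u)=0$, so $u$ is still regular unipotent.

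In case (i), $h$ has distinct eigenvalues and $\det(hu^{-1})\ne1$. So $h$ and $hu^{-1}$ are semisimple, and they generate $\Gamma^g$. The decomposition group at $\infty$ surjects onto $\Gamma/\Gamma^g$. It centralizes $h$, because $\mu_N\subset K$, so it has order prime to $p$. Hence neither $\Gamma^g$ nor $\Gamma$ has a quotient of order $p$.

In case (ii), the same conclusion holds for any irreducible group once $p\ge2n+2$ [GHTT]. The Zariski closure of the complex monodromy group is reductive and contains a regular unipotent element. It therefore contains a principal $\mathrm{SL}_2$. So some monodromy element has distinct eigenvalues, and these stay distinct modulo large $p$.

Suppose $\Gamma$ permutes a decomposition into $m>1$ subspaces. The regular unipotent $u$ permutes them transitively, so $m$ is a power of $p$. A pseudo-reflection that moves a summand must exchange two lines and have determinant $-1$. But $\det(hu^{-1})$ has odd order. So $hu^{-1}$ fixes every summand, and $\Gamma^g$ has a cyclic quotient of order $m$. This is a contradiction.

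Finally, the quotient of $\Gamma^g$ by the normal closure of $hu^{-1}$ is generated by $u$. It is a $p$-group, hence trivial. So pulling back by $s\mapsto s^m$ changes neither $\Gamma^g$ nor $\Gamma$. By Hilbert's irreducibility theorem [Se, Ch. 9], $\bar\rho_{\alpha,t}(G_K)=\Gamma$ outside a negligible set. ∎

## 3. Proof of Theorems A and B, assuming Theorem C

All parameter tuples in this section have nonzero entries of odd order. Call $\alpha$ *automorphic* if Theorem B holds for it. By Lemma 2.4 and soluble base change and descent, this does not depend on the choice of $N$. Every tuple of length one is automorphic, since $\rho_{\alpha,t}$ is then a Kummer character.

**Proposition 3.1.** *If one tuple of length $n\ge2$ is automorphic, then all are.*

*Proof.* Suppose $\alpha-\alpha'$ has $p$-power order and $(\alpha,p)$ satisfies (i) or (ii) of Lemma 2.5. Take a common odd denominator $N$ divisible by $p$. If one of the two tuples is automorphic, then Lemmas 2.1–2.5 verify the hypotheses of Theorem C for the other, for almost all small $t$. So $\alpha$ is automorphic if and only if $\alpha'$ is.

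Now let $\alpha$ be arbitrary. For a large prime $\ell$ put $b_\ell=(1/\ell,\dots,n/\ell)$. Case (ii), with $p=\ell$, links $\alpha$ to $\alpha+b_\ell$. Next remove the $p$-primary parts of $\alpha$ one prime at a time. Case (i) applies at each step, because the $\ell$-primary part remains $b_\ell$. So every $\alpha$ is linked to $b_\ell$ for all large $\ell$. ∎

To increase the rank we use Thorne's level raising theorem, the first theorem in the introduction of [T3].

**Theorem (Thorne).** *Let $F$ be a CM field. Let $\pi_1,\pi_2$ be cuspidal conjugate self-dual representations of $\mathrm{GL}_{n_1}(\mathbf A_F)$ and $\mathrm{GL}_{n_2}(\mathbf A_F)$, with $n=n_1+n_2$, such that $\pi=\pi_1\boxplus\pi_2$ is regular algebraic and $\iota$-ordinary. Assume:*

1. *$F/F^+$ is unramified at all finite places. The field $F$ contains an imaginary quadratic field $F_0$ in which $p$, and every prime below a ramified place of $\pi$, splits.*
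2. *The weights of $\pi_1,\pi_2$ at an embedding of $F$ depend only on its restriction to $F_0$.*
3. *At some place $w_0\nmid p$ we have $\pi_{i,w_0}=\mathrm{St}_{n_i}(\psi_i)$, with $\psi_i$ unramified and $\iota^{-1}(\psi_1\psi_2^{-1}|\cdot|^{-n/2})$ residually trivial. Moreover $\pi$ is unramified at all places other than $w_0,w_0^c$ of the same residue characteristic.*
4. *At some unramified place prime to $p$ and split over $F^+$, no ratio $\bar\chi_i/\bar\chi_j$ $(i\neq j)$ of the local constituents of $\overline{r_\iota(\pi)}$ equals $\bar\varepsilon$.*

*Then there is an $\iota$-ordinary RACSDC representation $\Pi$ of $\mathrm{GL}_n(\mathbf A_F)$ such that $\overline{r_\iota(\Pi)}\cong\overline{r_\iota(\pi)}$ and $\Pi_{w_0}$ is an unramified twist of Steinberg.*

**Proposition 3.2.** *If all tuples of length $n-1\geq1$ are automorphic, then some tuple of length $n$ is.*

*Proof.* Choose a prime $p>n+2$, and then a prime $\ell>n$ that is a primitive root modulo $p$. Put
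$$\beta=\Big(\frac1\ell,\dots,\frac{n-1}\ell\Big),\qquad\alpha=\Big(\beta,\frac1p\Big),\qquad K=\mathbf Q(\zeta_{\ell p}).$$
The field $K$ has exactly one place above $\ell$.

For almost all small $t$, the following hold:

* $\sigma=\rho_{\beta,t}$ is automorphic;
* Lemma 2.5(i) applies to $\sigma$;
* Lemma 2.1, Lemma 2.3 at $\ell$, and Lemma 2.4 apply to both $\sigma$ and $\rho_{\alpha,t}$.

Fix such a $t$.

Choose a large prime $r\equiv3\pmod4$ such that $p$, $\ell$ and all primes below ramified places of $\sigma$ split in $F_0=\mathbf Q(\sqrt{-r})$. Put $F=KF_0$. Then $\bar\sigma(G_F)=\bar\sigma(G_K)$. The extension $F/F^+$ is unramified at finite places, because $K/K^+$ is. There are exactly two places $w_0,w_0^c$ of $F$ above $\ell$.

Take a Hecke character of $F_0$ of conductor $(\sqrt{-r})$ that is given on principal ideals by $(x)\mapsto\big(\frac{x}{\sqrt{-r}}\big)x$. Restrict its $p$-adic realization to $G_F$, and divide by the Teichmüller lift of its reduction. Since $\bar\varepsilon|_{G_F}=1$, the resulting character $\xi$ satisfies
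$$\xi\xi^c=\varepsilon^{-1},\qquad\bar\xi=1 .$$
It is unramified outside $p$, because the ramification at $r$ had order two. Its Hodge–Tate weight is $1$ above one embedding of $F_0$ and $0$ above the other.

The representation $(\sigma|_{G_F}\otimes\xi)\oplus(\xi^c)^{n-1}$ is attached to a sum $\pi_1\boxplus\pi_2$ of conjugate self-dual cuspidal representations. According to the embedding of $F_0$, its Hodge–Tate weights are
$$\{1,\dots,n-1\}\cup\{0\}\quad\text{or}\quad\{0,\dots,n-2\}\cup\{n-1\}.$$
Since $p$ splits in $F_0$ and $\pi_1$ is a twist of Steinberg above $p$, these are also the normalized slopes at each place above $p$. So $\pi_1\boxplus\pi_2$ is regular algebraic and $\iota$-ordinary.

Conditions 1 and 2 hold by construction. Condition 3 follows from Lemma 2.3, since $\bar\varepsilon=\bar\xi=1$. Condition 4 follows from the Chebotarev density theorem, since the image of $\bar\sigma\oplus1$ contains an element with distinct eigenvalues.

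We obtain an $\iota$-ordinary $\Pi$, Steinberg at $w_0$, with residual representation $\bar\sigma\oplus1$. By Lemma 2.2(2) this is $\bar\rho_{\alpha,t}|_{G_F}$. The reducible case of Theorem C shows that $\rho_{\alpha,t}|_{G_F}$ is automorphic. Now descend to $K$. ∎

Theorem B follows by induction on $n$.

*Proof of Theorem A.* Take $\alpha=(1/N,\dots,(N-1)/N)$. By Katz [K2],
$$V_\lambda|_{G_K}\cong\rho_{\alpha,\lambda^{-N}}\otimes\eta$$
for a character $\eta$ of $G_K$. Comparing Hodge–Tate weights shows that $\eta$ has finite order. The preimage of a negligible set under $\lambda\mapsto\lambda^{-N}$ is thin. So Theorem B shows that $V_\lambda|_{G_K}$ is automorphic, and irreducible, for $\lambda$ as in the statement. Soluble descent finishes the proof. ∎

*Proof of the Corollary.* The Frobenius polynomials of $V_\lambda$ are rational. The geometric monodromy of the family is Zariski dense in $\mathrm{Sp}_n$ [HST, §1]. So, outside a thin set, $V_\lambda$ has Zariski dense image in $\mathrm{GSp}_n$ [Se, §10.6]. By Lemma 2.3 we may also make $V_\lambda$ Steinberg at any prescribed prime other than $p$. Finitely many twist classes would have only finitely many Steinberg primes. ∎

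## 4. Proof of Theorem C

### 4.1. Reductions

Being semisimple and Steinberg at one place, $\rho$ is irreducible on every open subgroup.

Let $p^a=\#\mu_{p^\infty}(F)$. Call $L/F$ *permissible* if $L=FL^+$ for a tower $L^+/F^+$ of totally real cyclic extensions, and $L$ is linearly disjoint over $F$ from the field cut out by $\bar\rho$ and $\zeta_{p^{a+1}}$. Such an extension preserves $a$ and all the hypotheses, and it suffices to prove automorphy over $L$. Its completions can be prescribed at finitely many places [CHT, Lemma 4.1.2]. So we may assume the following.

* $F/F^+$ is unramified at finite places, and $[F^+:\mathbf Q]$ is even.
* $\rho$ and $\pi$ are unramified outside a finite set $S=S_p\sqcup\Sigma\sqcup S_u$ of places of $F^+$ that split in $F$. Here $S_p$ is the set of places above $p$, and $\Sigma$ is nonempty of even cardinality. For $v\in S$ we choose a place of $F$ above it, also written $v$, with decomposition group $G_v$.
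* $\bar\rho|_{G_v}$ is trivial for $v\in S$. For $v\in S_p$, the representation $\rho|_{G_v}$ is triangular with inertial characters $1,\dots,\varepsilon^{1-n}$.
* For $v\in T:=\Sigma\cup S_u$, we have $q_v\equiv1\pmod{p^{a+n}}$, and $\rho$ and $r_\iota(\pi)$ are unipotently ramified. Both are Steinberg at $\Sigma$.

Put $\nu=|S_u|$ and choose a large prime
$$\delta>n(n+1)(\nu+1)+3.\tag{4.1}$$
By the Grunwald–Wang theorem, we can make one more permissible extension, cyclic of degree $\delta$, in which $S_p\cup S_u$ is inert and $\Sigma$ splits. This does not change $\nu$. Call the new field $F$. Put $d=[F^+:\mathbf Q]$, and $d_v=[F_v:\mathbf Q_p]\ge\delta$ for $v\in S_p$.

From now on we also require a permissible $L^+$ to have an even number of places above $\Sigma$. This can always be arranged by a further quadratic extension.

Let $\mathcal O$ be a sufficiently large $p$-adic coefficient ring, with uniformizer $\varpi$ and residue field $k$. The constituents of $\bar\rho$ are distinct and conjugate self-dual. So, after conjugation, $\rho$ and $r_\iota(\pi)$ extend to lifts of a single Schur homomorphism $\bar r:G_{F^+}\to\mathcal G_n(k)$, with the same totally odd multiplier [T1, §3.1]. Here $\mathcal G_n$ is the group of [CHT, §2.1].

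### 4.2. Deformation rings

Put
$$I=\prod_{v\in S_p}\mathcal O_{F_v}^\times/\mu(F_v)\cong\mathbf Z_p^d,\qquad\Lambda=\mathcal O[[I^n]].$$
Let $\psi_{v,1},\dots,\psi_{v,n}$ be the universal characters of inertia at $v$. We use the following local lifting rings. Their properties are in [T1, Props. 3.14–3.17]; see also [Ta] and [ANT, §3.1].

* For $v\in S_p$, let $R_v$ be the reduced ring of lifts having an invariant flag with inertial characters $\psi_{v,i}$. It is $\mathcal O$-flat and geometrically irreducible, of dimension $1+n^2+d_vn(n+1)/2$.
* For $v\in\Sigma$, let $R_v$ be the Steinberg ring. It is $\mathcal O$-flat and geometrically irreducible, of dimension $1+n^2$. This condition is stable under unramified twists. At its characteristic $p$ points, inertia is unipotent and Frobenius has a single eigenvalue.
* For $v\in S_u$, let $\chi_v$ be an $n$-tuple of characters of $k(v)^\times$ of $p$-power order. Let $R_v^{\chi}$ classify lifts whose characteristic polynomial on inertia is given by $\chi_v$. Then $R_v^\chi/\varpi=R_v^1/\varpi$. If the characters are distinct, $R_v^\chi$ is geometrically irreducible of dimension $1+n^2$. The ring $R_v^1$ is equidimensional of that dimension, and each minimal prime of $R^1_v/\varpi$ contains a unique minimal prime of $R_v^1$. In both cases the generic points have characteristic zero.

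After enlarging $\mathcal O$, these statements about components pass to completed tensor products [BGHT, Lemma 3.3]. We use $\chi=1$, and one choice of $\chi$ with distinct characters of order dividing $p^n$. These characters are trivial on $\mu_{p^a}$.

For permissible $L$, impose these conditions at the places above $S$. This gives global deformation rings $R_L^\chi$ over $\Lambda_L$. Write $R_L=R_L^1$ and $R=R_F$. Restriction gives maps $R_L\to R$.

Let $P_L^\chi\subset R_L^\chi$ be the closed $\Lambda_L$-subalgebra generated by the coefficients of characteristic polynomials. By [ANT, Prop. 3.2], it is the ring of invariants of an involution $\tau$. The involution is trivial if $\bar\rho$ is irreducible, and is conjugation by $\mathrm{diag}(1,\dots,1,-1)$ otherwise. In particular $R^\chi_L$ is finite over $P^\chi_L$.

**Lemma 4.1.** *Partition the irreducible components of $\operatorname{Spec}R$ into two nonempty classes. Then some two components from different classes meet in dimension at least $nd-n^2\nu-2$.*

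*Proof.* The completed tensor product $R^{\rm loc}$ of the local rings is equidimensional of dimension $e=1+n^2|S|+dn(n+1)/2$. All its components contain the fibre over the closed point of $\widehat\bigotimes_{v\in S_u}R_v^1$. This fibre has dimension $e-n^2\nu-1$.

The $S$-framed global ring is a power series ring over $R$ in $n^2|S|$ variables. By [CHT, §§2.2–2.3], it has a presentation over $R^{\rm loc}$ in which the number of variables minus the number of relations is at least
$$-dn(n-1)/2-h^0(G_{F^+},\operatorname{ad}\bar r(1))\ \ge\ -dn(n-1)/2-2 .$$
By Grothendieck's connectedness theorem [SGA2, XIII, 2.1], each relation lowers the connectedness dimension by at most one. The bound follows. ∎

### 4.3. Hida theory

Let $L$ be permissible. Take the definite unitary group $G/L^+$ of [CHT, §3.3]. It is attached to a division algebra $\mathfrak D/L$ that remains a division algebra above $\Sigma$, and it is quasi-split at the other finite places.

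Use maximal compact level above $\Sigma$, Iwahori level with character $\chi$ above $S_u$, and hyperspecial level away from $S$. Above $p$, use matrices that are upper triangular modulo $p^m$ with diagonal entries in $\mu(L_v)(1+p^m\mathcal O_{L_v})$. Let $\mathcal M_L^\chi$ be the inverse limit over $m$ of the duals of the spaces of weight zero ordinary forms, localized at $\bar\rho$. Write $\mathcal M_L=\mathcal M^1_L$.

A *Taylor–Wiles set of level $j$* is a finite set $Q$ of places of $L^+$ away from $S$ and split in $L$, such that $q_v\equiv1\pmod{p^{a+j}}$ and $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues. Lifts at such a place are sums of $n$ characters. Allow these characters to have order dividing $p^j$ on inertia. This gives a ring $R^\chi_{L,Q}$ over $\mathcal O[\Delta_Q]$, where $\Delta_Q=(\mathbf Z/p^j)^{n|Q|}$. Its quotient by the augmentation ideal is $R_L^\chi$. Let $\mathcal M_{L,Q}^\chi$ be the module with the corresponding level at $Q$, localized at an ordering of the eigenvalues.

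We need the following standard facts; see [Ge, §2] and [T1, §4].

* **(H1)** $\mathcal M^\chi_{L,Q}$ is finite free over $\Lambda_L[\Delta_Q]$, with $\Delta_Q$-coinvariants $\mathcal M_L^\chi$. It is compatibly a module over $P^\chi_{L,Q}=(R^\chi_{L,Q})^\tau$. Modulo $\varpi$, all these data are independent of $\chi$.
* **(H2)** $\mathcal M_F\ne0$. For $L\subset L'$, restriction maps $\operatorname{Supp}\mathcal M_L$ into $\operatorname{Supp}\mathcal M_{L'}$.
* **(H3)** A characteristic zero point of $\operatorname{Supp}\mathcal M_L$ with $\psi_{v,i}=\varepsilon^{1-i}$ for all $v,i$ is automorphic.

The references make the level sufficiently small by using a place with $q_v\not\equiv1\pmod p$. No such place exists here. Smallness is used to ensure that the finite stabilizers in $G(L^+)$ map trivially to the diamond groups at $p$, to $\Delta_Q$, and under $\chi$. We check this directly.

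All these targets are $p$-groups, so it suffices to consider $x\in G(L^+)$ of $p$-power order. If $x\notin L$, the field $L(x)\subset\mathfrak D$ contains $L(\zeta_{p^{a+1}})$. The places above $\Sigma$ split in that field, which is impossible because $\mathfrak D$ is a division algebra there. So $x\in\mu_{p^a}$. This group maps trivially to every target by construction.

We also recall why the remaining assertions need no further condition on $p$.

* For $v\in Q$, the mod $\varpi$ Iwahori–Hecke algebra is $k[\mathbf Z^n\rtimes S_n]$. The group $S_n$ fixes spherical vectors and permutes the $n!$ generalized eigenspaces transitively. So the projection of spherical forms to one eigenspace is injective modulo $\varpi$. The ranks agree, because the Iwahori-spherical representations that occur are irreducible unramified principal series. This gives the statement on coinvariants in (H1).
* The representation $\pi$ transfers to $G$, and ordinary forms modulo $\varpi$ are independent of the weight. The residual diamond character of $\pi$ is trivial, because $\bar\rho$ is trivial above $p$. So $\mathcal M_F\ne0$.
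* The rest of (H2) is soluble base change applied to the dense set of classical points. Statement (H3) is Hida's control theorem.

Let $Z_L\subset\operatorname{Spec}R$ be the preimage of $\operatorname{Supp}\mathcal M_L\subset\operatorname{Spec}P_L$. It is closed and grows with $L$. By (H1) and (H2), $\dim Z_F=1+nd$.

**Lemma 4.2.** *$Z_L$ is finite over $\operatorname{Spec}\Lambda$.*

*Proof.* Let $\mathfrak q\in Z_L$ contain the maximal ideal of $\Lambda$. Since $\mathcal M_L$ is finite over $\Lambda_L$, the prime $\mathfrak q$ pulls back to the maximal ideal of $P_L$. Every $g\in G_F$ has a power in $G_L$. So the characteristic polynomial of $g$ modulo $\mathfrak q$ has coefficients algebraic over $k$, hence in $k$. Thus $\mathfrak q\cap P_F$ is maximal, and so is $\mathfrak q$. ∎

### 4.4. Good primes

Let $\mathfrak p\subset R$ be a prime of dimension one and characteristic $p$. After enlarging $\mathcal O$, the normalization of $R/\mathfrak p$ is $A=k[[X]]$. Put $E=k((X))$, and let $\rho_{\mathfrak p}:G_F\to\mathrm{GL}_n(A)$ be the resulting representation. Call $\mathfrak p$ *good* if:

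* (a) $\rho_{\mathfrak p}\otimes E$ is absolutely irreducible;
* (b) for each $v\in S_p$, the $\psi_{v,i}$ are pairwise distinct modulo $\mathfrak p$;
* (c) for each $v\in S_u$, a chosen Frobenius lift acts unipotently.

**Lemma 4.3.** *Every closed $Z\subset Z_L$ with $\dim Z\ge nd-n^2\nu-2$ contains a good prime.*

*Proof.* Imposing $\varpi=0$ and condition (c) takes $1+n\nu$ equations. By (4.1), the resulting set has dimension greater than $nd-\delta$. Primes of dimension one are dense in it. By Lemma 4.2, it suffices to show that those failing (a) or (b) lie over a closed subset of $\operatorname{Spec}\Lambda/\varpi$ of codimension at least $\delta$. For (b) this holds because $d_v\ge\delta$.

For (a), let $I_0\subset I$ be the closed subgroup generated by the elements $y/y^c$, where $y\in F^\times$ has divisor supported above $\Sigma$. We claim that $I_0$ has rank at least $\delta$.

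Let $C$ be the Galois group of the last cyclic extension in §4.1. Let $y$ generate a power of a prime above $\Sigma$, and put $z=y/y^c$. The elements $gz$, for $g\in C$, are multiplicatively independent. By Brumer's theorem [Br],
$$\sum_{g\in C}\omega(g)\log_p(gz)\ne0$$
for every character $\omega$ of $C$. So $\log z$ generates a copy of the regular representation in $I\otimes\mathbf Q_p\cong(F\otimes\mathbf Q_p)^{c=-1}$. This proves the claim.

Suppose (a) fails. Then $\bar\rho=\bar\sigma\oplus1$, and, after extending $E$, the representation $\rho_{\mathfrak p}$ has a one-dimensional constituent $\eta$ lifting $1$. It satisfies $\eta\eta^c=1$. Put
$$\theta=\det\rho_{\mathfrak p}\cdot(\det\bar\rho)^{-1}\eta^{-n}.$$
This character satisfies $\theta\theta^c=1$ and is unramified outside $p$. It is trivial on the decomposition groups above $\Sigma$, where Frobenius has a single eigenvalue. By class field theory it kills $I_0$.

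On inertia at $v\in S_p$, we have $\theta=\psi_{v,i(v)}^{-n}\prod_j\psi_{v,j}$ for some index $i(v)$. So, modulo $\mathfrak p$, the universal character of $I^n$ kills the image of $I_0$ under one of finitely many injections $I\to I^n$. This is a closed condition of codimension at least $\delta$. ∎

**Lemma 4.4.** *Let $\mathfrak p$ be good and $L$ permissible. Put $L_\infty=L(\mu_{p^\infty})$ and $H=\ker(\bar\rho|_{G_{L_\infty}})$. Then $\rho_{\mathfrak p}|_H$ is absolutely irreducible over $E$.*

*Proof.* The group $1+XA$ is torsion free. So, by (b), the restriction of $\rho_{\mathfrak p}$ to any open normal subgroup is multiplicity free. If such a restriction were reducible, then $\rho_{\mathfrak p}$ would be induced from a subgroup of index $m$, with $2\le m\le n$. Then $\bar\rho$ would be the semisimplification of an induced representation. We rule this out using hypothesis 4.

If $\bar\rho$ is irreducible, it contradicts primitivity. If $\bar\rho$ is reducible and $n=2$, it forces $\bar\sigma^2=1$. Suppose $\bar\rho$ is reducible and $n\ge3$. The normal core of the subgroup has index prime to $p$, since $p>n$. So its image under $\bar\sigma$ contains a regular unipotent element, and $\bar\sigma$ stays irreducible on it. But all constituents on the core have dimension at most $n/2<n-1$.

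Therefore the identity component of the Zariski closure of $\rho_{\mathfrak p}(G_F)$ acts irreducibly. So does its derived group. The group $H$ contains the commutator subgroup of an open subgroup of $G_F$, so the Zariski closure of its image contains that derived group. ∎

### 4.5. Taylor–Wiles primes

Keep this notation. Let $W=\operatorname{ad}\rho_{\mathfrak p}$, an $A[G_{L^+}]$-module. Complex conjugation acts on the scalars by $-1$, and $\bar\varepsilon$ is the quadratic character of $L/L^+$. So **$G_{L^+}$ acts trivially on the scalars in $W(1)$.**

Call $\gamma\in G_{L_\infty}$ *regular* if $\bar\rho(\gamma)$ has distinct eigenvalues. Since $\Gamma$ has no quotient of order $p$, we have $G_L/H\cong\Gamma\times\mathbf Z_p$. In particular regular elements exist.

**Lemma 4.5.** *There are regular elements $\gamma_1,\dots,\gamma_b$ such that the kernel of*
$$H^1(G_{L^+,S},W(1))\longrightarrow\bigoplus_iW/(\gamma_i-1)W$$
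*has $A$-rank at most one.*

*Proof.* Work over $E$, where the source is finite dimensional. It suffices to bound the space of classes $[\phi]$ with $\phi(\gamma)\in(\gamma-1)W_E$ for *all* regular $\gamma$. Such a class satisfies $\operatorname{tr}(\phi(\gamma)\rho_{\mathfrak p}(\gamma))=0$ for all regular $\gamma$.

On $G_L$ the Tate twist is trivial. So $\tilde\rho=(1+\epsilon\phi)\rho_{\mathfrak p}$ is a representation of $G_L$ over the dual numbers $E[\epsilon]$. Let $\mathcal A\subset M_n(E[\epsilon])$ be the $E$-span of $\tilde\rho(H)$. By Lemma 4.4 and Burnside's theorem, this algebra surjects onto $M_n(E)$. The kernel is a sub-bimodule of $\epsilon M_n(E)$, so it is zero or everything.

Fix a regular $\gamma_0$. Every element of $\gamma_0H$ is regular. So the functional
$$x\longmapsto\text{the }\epsilon\text{-coefficient of }\operatorname{tr}(\tilde\rho(\gamma_0)x)$$
vanishes on $\mathcal A$. It does not vanish on $\epsilon M_n(E)$. Hence the kernel is zero, and $\mathcal A$ is the graph of an $E$-linear derivation of $M_n(E)$. Such a derivation is inner, so $\phi|_H$ is a coboundary.

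Thus $[\phi]$ is inflated from
$$H^1(G_{L^+}/H,W_E(1)^H)=\operatorname{Hom}(G_{L^+}/H,E).$$
This space embeds in $\operatorname{Hom}(\Gamma\times\mathbf Z_p,E)$, which has dimension one. ∎

Put $W_m=W/X^mW$. The cokernel of $H^1(W(1))/X^m\hookrightarrow H^1(W_m(1))$ has bounded length, because $H^2(G_{L^+,S},W(1))$ is finitely generated.

By the Chebotarev density theorem, choose for each $j$ a Taylor–Wiles set $Q_j$ of level $j$ and size $b$. We take its Frobenius elements to agree with the $\gamma_i$ on $W_j(1)$, and on the finitely many cocycles of $G_{L^+,S}$ valued in $W_m(1)$ for $m\le j$. Then
$$\operatorname{length}\ker\Big(H^1(G_{L^+,S},W_m(1))\to\bigoplus_{v\in Q_j}H^1(G_v,W_m(1))\Big)\le m+O(1)\tag{4.2}$$
for $m\le j$. Here and below, $O(1)$ is independent of $m$ and $j$.

### 4.6. Patching

**Proposition 4.6.** *If $\mathfrak p\in Z_L$ is good, then there is a permissible $L'\supset L$ such that every prime contained in $\mathfrak p$ lies in $Z_{L'}$.*

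*Proof.* Unipotent matrices in characteristic $p$ have finite order. So for $v\in T$ the projective image of $\rho_{\mathfrak p}|_{G_v}$ is finite. After enlarging $L$, we may assume that $\rho_{\mathfrak p}$ is trivial at the places above $S_u$, and is unramified and scalar at the places above $\Sigma$. In this proof $S_p$, $T$, $d$ and $d_v$ refer to $L$. Let $x:R_L\to A$ be the given point.

*Step 1: the patched objects.* Put $B^\chi=\widehat\bigotimes_{v\in T}R_v^\chi$, where $R_v^\chi=R_v$ above $\Sigma$. Frame the rings $R^\chi_{L,Q_j}$ at $T$. This adjoins $n^2|T|$ variables, on which we let $\tau$ act trivially. Let $S_\infty$ be the power series ring over $\Lambda_L[[\mathbf Z_p^{nb}]]$ in these variables, and let $\mathfrak a=\ker(S_\infty\to\Lambda_L)$.

Apply the usual diagonal argument to (H1), simultaneously for $\chi$ and $1$. It gives:

* a complete Noetherian local ring $R^\chi_\infty$, which is an algebra over $B^\chi$ and over $S_\infty$, with an $S_\infty$-linear involution $\tau$ and a surjection $R^\chi_\infty/\mathfrak a\to R^\chi_L$;
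* a module $\mathcal M_\infty^\chi$ over $P_\infty^\chi=(R_\infty^\chi)^\tau$, finite free over $S_\infty$, with $\mathcal M_\infty^\chi/\mathfrak a=\mathcal M_L^\chi$.

Modulo $\varpi$ these data do not depend on $\chi$. Modulo any fixed power of its maximal ideal, $R^\chi_\infty$ agrees with the framed ring at $Q_j$ for infinitely many $j$.

Let $\mathfrak x$ be the kernel of the surjection $R_\infty^\chi[[X]]\to A$ given by $x$ and $X\mapsto X$. At each place above $\Sigma$, lift the scalar Frobenius of $\rho_{\mathfrak p}$ to $\mathcal O[[X]]^\times$. Twist the framed local lift by the inverse of the resulting unramified character. This gives a new map $B^\chi\to R^\chi_\infty[[X]]$ that sends the maximal ideal $\mathfrak m_B$ into $\mathfrak x$. We use this map from now on.

*Step 2: the tangent space.* We claim that the $A$-module $\mathfrak x/(\mathfrak x^2,\mathfrak m_B)$ has rank at most $g=nd+nb$.

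First let $v\in S_p$. By (b), some inertia element has distinct eigenvalues at $x$. Near $x$, the proper scheme of invariant flags is therefore a closed subscheme of the lifting space. So every $E[\epsilon]$-valued tangent vector of $R_v$ at $x$ preserves a deformed flag, and the deformations of the $\psi_{v,i}$ are determined by the representation. We count dimensions.

* The flag contributes $n(n-1)/2$.
* Each diagonal entry contributes $\dim\operatorname{Hom}(L_v^\times/\mu(L_v),E)=d_v+1$.
* Each entry above the diagonal contributes at most $d_v+1$. This follows from local duality and the Euler characteristic formula, since its character differs from $\bar\varepsilon=1$.

The total is at most $n^2+d_vn(n+1)/2$.

Now take $j\ge m$ suitably large. A homomorphism $\mathfrak x/(\mathfrak x^2,\mathfrak m_B)\to A/X^m$ gives a class in $H^1(G_{L^+,S\cup Q_j},W_m)$ that satisfies local conditions $\mathcal S_v$. These are zero at $T$, the image of the tangent space of $R_v$ at $S_p$, and unrestricted at $Q_j$. Write $h^0_v=\operatorname{length}H^0(G_v,W_m)$. The local terms in the Greenberg–Wiles formula are:

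| place | $\operatorname{length}\mathcal S_v-h_v^0$ |
|---|---|
| $v\in S_p$ | at most $m\,d_vn(n+1)/2+O(1)$ |
| $v\in T$ | $-h^0_v$ |
| $v\in Q_j$ | $mn$ |
| $v\mid\infty$ | $-m\,n(n-1)/2$ |

The map from homomorphisms to classes has kernel of length at most $\sum_{v\in T}h_v^0+O(1)$. The sum comes from the frames, and the bounded term from the $\psi_{v,i}$.

The dual Selmer group has length at most $m+O(1)$, by (4.2). We have $H^0(G_{L^+},W_m)=0$ because $\bar r$ is Schur. The group $H^0(G_{L^+},W_m(1))$ contains the scalars, so it has length at least $m$. The Greenberg–Wiles formula therefore bounds the length of the module of homomorphisms by
$$m-m+m\,d\,\frac{n(n+1)}2-m\,d\,\frac{n(n-1)}2+mnb+O(1)=mg+O(1).$$
Letting $m\to\infty$ proves the claim.

*Step 3: the local model.* Let $\hat B^\chi$ be the completed local ring of $B^\chi[[X]]$ at $\mathfrak m_BB^\chi[[X]]$. Its residue field is $E$. By Step 2, the completed local ring of $R_\infty^\chi[[X]]$ at $\mathfrak x$ is a quotient of
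$$D^\chi=\hat B^\chi[[y_1,\dots,y_g]].$$
We choose the surjections for $\chi$ and $1$ compatibly modulo $\varpi$. Note that
$$\dim D^\chi=1+n^2|T|+nd+nb=\dim S_\infty.$$

The map $B^\chi\to\hat B^\chi$ is faithfully flat, and it is regular by excellence. Let $\mathfrak q$ be a minimal prime of $B^\chi$ or of $B^\chi/\varpi$. Since $\mathcal O$ is large, the normalization of $B^\chi/\mathfrak q$ is local with residue field $k$. Its base change to $\hat B^\chi$ is then local and normal, hence a domain. So $\mathfrak q\hat B^\chi$ is prime.

Thus $D^\chi$ and $D^\chi/\varpi$ have the same pattern of components as $B^\chi$ and $B^\chi/\varpi$. For distinct characters, $\operatorname{Spec}D^\chi$ is irreducible. Each component of $\operatorname{Spec}D^1$ contains a generic point of the special fibre that lies on no other component.

*Step 4: the support.* We check that $R^\chi_\infty[[X]]$ is étale over $P_\infty^\chi[[X]]$ at $\mathfrak x$. This is clear if $\bar\rho$ is irreducible. Otherwise $\tau$ does not fix $x$, since $\rho_{\mathfrak p}|_{G_L}$ commutes with no nonscalar matrix. So some element $w$ with $\tau w=-w$ lies outside $\mathfrak x$. After inverting $w^2$, the extension is obtained by adjoining a square root of the unit $w^2$, and is étale.

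Let $\mathcal N^\chi$ be the completed localization at $\mathfrak x$ of $R^\chi_\infty[[X]]\otimes_{P^\chi_\infty}\mathcal M_\infty^\chi$. It is nonzero, because $\mathfrak p\in Z_L$ and $\mathcal N^\chi/\varpi=\mathcal N^1/\varpi$.

The module $\mathcal M^\chi_\infty[[X]]$ is Cohen–Macaulay of dimension $\dim S_\infty+1$, and $\mathfrak x$ has dimension one. So $\mathcal N^\chi$ has depth $\dim S_\infty=\dim D^\chi$. Its support is therefore a union of components of $\operatorname{Spec}D^\chi$.

For distinct characters the support is everything. Hence $\operatorname{Supp}\mathcal N^1$ contains the whole special fibre. By Step 3 it is all of $\operatorname{Spec}D^1$.

It follows that every prime contained in $\mathfrak x$ lies over $\operatorname{Supp}\mathcal M^1_\infty$. Reducing modulo $\mathfrak a$, every prime of $R_L$ contained in $\ker x$ lies over $\operatorname{Supp}\mathcal M_L$. ∎

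### 4.7. Conclusion

Call a component of $\operatorname{Spec}R$ *automorphic* if it lies in some $Z_L$. By Lemma 4.3, $Z_F$ contains a good prime. By Proposition 4.6, the components through this prime are automorphic.

Suppose some component is not automorphic. By Lemma 4.1, an automorphic component meets a non-automorphic one in dimension at least $nd-n^2\nu-2$. By Lemma 4.3, their intersection contains a good prime. Proposition 4.6 then makes both components automorphic, which is a contradiction.

So the point defined by $\rho$ lies in some $Z_L$. By (H3), $\rho|_{G_L}$ is automorphic. Soluble descent proves Theorem C. ∎
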